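# Monoidal categorification and quantum positivity for cluster algebras via shuffle bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every skew-symmetric quantum cluster algebra we construct an abelian monoidal category in which all cluster monomials are classes of real simple objects. Its Grothendieck ring lies between the cluster algebra and the upper cluster algebra. It equals the latter whenever there is a reddening sequence. The construction also covers large skew-symmetrizable classes of arbitrary rank, including all matrices whose symmetrizers are powers of one prime. For these classes it proves the quantum positivity conjecture.

## 1. Introduction

A *monoidal categorification* of a cluster algebra is an abelian monoidal category whose Grothendieck ring is that algebra, and in which every cluster monomial is the class of a real simple object. Here *real* means that the tensor square is simple. The notion is due to Hernandez and Leclerc [HL]. We use the version from the introduction of [KKKO], which does not require every real simple object to be a cluster monomial.

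Huang, Li and Yang [HLY], motivated by positivity beyond the skew-symmetric case, study how such a categorification passes to sub-seeds when it exists. This paper addresses its existence.

**Previous results.** Monoidal categorifications are known for special families:

- those arising from quantum affine algebras and from acyclic quivers [HL, Na, KQ, Q1];
- quantum unipotent coordinate rings of symmetric type [KKKO];
- braid varieties [Bi];
- certain Coulomb branches [CW, Liu].

To my knowledge, no construction was known for a general quiver.

Classical Laurent positivity is known for all skew-symmetrizable matrices [LS, GHKK]. For the quantum cluster algebras of [BZ], positivity is known in the skew-symmetric case [Da], in rank two [Ru], and for orbifold types (see [Hu]). Tang [Ta] recently treated rank three, relying on a mutation-acyclic theorem announced there. Strongly positive quantum theta bases are known in the skew-symmetric case [DM]. In the skew-symmetrizable case, quantum greedy elements already fail to be positive in rank two [LLRZ].

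**The result.** Let $(\widetilde B,\Lambda)$ be a compatible pair with principal part $B=(b_{ij})_{i,j\in I}$ and symmetrizers $d_i$. Let $\mathcal A\subseteq\mathcal U$ be its quantum cluster algebra and upper cluster algebra over $\mathbb Z[v^{\pm1}]$, where $v=q^{1/2}$ and frozen variables are inverted. Consider three conditions.

- **(a)** There is a prime $p$ such that, on each connected component of $B$, the integer $L/e$ is a power of $p$ (possibly $1$). Here $L=\operatorname{lcm}(d_i)$, and $e$ is the gcd of $L$ and all $d_ib_{ij}$.
- **(b)** $B$ is built from $1\times1$ matrices by mutations and triangular extensions. This includes all mutation-acyclic $B$.
- **(c)** $|I|\le 3$.

Condition (a) holds for **every skew-symmetric $B$**. It also holds whenever all ratios $d_i/d_j$ are powers of one prime, as for the symmetrizers of any irreducible finite or affine root system.

**Theorem A.** *Assume (a), (b) or (c). There is a finite-length abelian monoidal category $\mathcal C$, with biexact tensor product and a degree shift, and an injective $\mathbb Z[v^{\pm1}]$-algebra homomorphism $\chi:K_0(\mathcal C)\to\mathcal U$ such that:*

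1. *Every quantum cluster monomial is the class of a real simple object. In particular $\mathcal A\subseteq K_0(\mathcal C)\subseteq\mathcal U$.*
2. *The class of every object has Laurent coefficients in $\mathbb N[v^{\pm1}]$ in every seed.*
3. *If $\mathcal A=\mathcal U$, or if $B$ has a reddening sequence, then $K_0(\mathcal C)=\mathcal U$.*

*The same holds at $v=1$, with an ungraded category, for classical cluster algebras with $\widetilde B$ of full rank.*

**Corollary B.** *Quantum Laurent positivity holds under (a), (b) or (c). In the situation of (3), $\mathcal U$ has a basis that contains all cluster monomials, is positive in every seed, and has structure constants in $\mathbb N[v^{\pm1}]$.*

The main new assertions are the categorification for arbitrary quivers, and positivity under (a) and (b) beyond the cases listed above. I do not prove quantum positivity for every skew-symmetrizable matrix. Section 7 shows where the method stops.

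**Sources of ideas.** We use the spherical subalgebra of the Kontsevich–Soibelman shuffle algebra [KS], with weighted kernels like those of quiver Hecke algebras. Gaiotto, Grygoryev and Li [GGL] conjectured that framed bimodules over the spherical algebra model categories of line defects. They argued that these bimodules should be free on one side and suggested a chiral Hopf-bimodule structure. Our category is a precise version of that proposal. Our freeness argument is modelled on the fundamental theorem of Hopf modules. The central step, Theorem 4.1, is an elementary counterpart of the mutation formula in [KS] for quivers with potential. The proof of (3) follows the strategy of Qin [Q2].

## 2. Seeds and kernels

### 2.1. Quantum seeds

Write $[a]_+=\max(a,0)$. Let $M=\mathbb Z^{\widetilde I}$ have basis $f_i$, where $\widetilde I\supseteq I$. Let $b_j\in M$, for $j\in I$, be the columns of $\widetilde B$. Compatibility means that the integral skew form $\Lambda$ satisfies
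$$\Lambda(b_j,m)=d_jm_j,\qquad d_j>0 .$$
In particular the $b_j$ are linearly independent. Put $\omega_{ij}=\Lambda(b_i,b_j)=d_ib_{ij}$.

The quantum torus $\mathcal T$ has basis $X^m$, with $X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'}$. The cluster monomials of this seed are the $X^g$ with $g_i\ge0$ for all $i\in I$.

Let $M^+=\sum_j\mathbb Nb_j$, and order $M$ by this cone. A subset of $M$ is *bounded below* if it lies in finitely many translates of $M^+$. Let $\widehat{\mathcal T}$ be the ring of series $\sum c_mX^m$ with $c_m\in\mathbb Z((v))$ and support bounded below. Put
$$E_k=\prod_{r\ge0}\bigl(1+v^{d_k(2r+1)}X^{b_k}\bigr).$$

Fix $k\in I$, and define the bijection $\tau(m)=m+[m_k]_+b_k$ of $M$. We realize the mutated compatible pair on the same $(M,\Lambda)$ by
$$f'_k=-f_k+[-b_k]_+,\qquad f'_i=f_i\ (i\ne k),\qquad b'_k=-b_k,\qquad b'_j=\tau(b_j)\ (j\neq k).$$
Primes will refer to this seed. A direct computation gives $E_kX^{f'_i}E_k^{-1}=X^{f_i}$ for $i\neq k$, and
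$$E_kX^{f'_k}E_k^{-1}=X^{f'_k}+X^{f'_k+b_k}.$$
This is the exchange relation. Hence, for $u,u'\in\mathcal T$,
$$u=E_ku'E_k^{-1}\iff u'\text{ is the expansion of }u\text{ in the mutated seed}. \tag{2.1}$$

A *line* is a coset of $\mathbb Zb_k$. Conjugation by $E_k$ acts on each line separately. We will also use
$$\Lambda(\tau m,\tau n)=\Lambda(m,n)+d_k\bigl([-m_k]_+[n_k]_+-[m_k]_+[-n_k]_+\bigr). \tag{2.2}$$

### 2.2. Kernels

Let $\Bbbk$ be an algebraically closed field. A variable of *colour* $i\in I$ has polynomial degree $2d_i$.

A *kernel* is a family of nonzero homogeneous polynomials $\zeta_{ij}(z,w)$ over $\Bbbk$, with $z$ of colour $i$ and $w$ of colour $j$, such that:

- $\zeta_{ii}=1$;
- neither $z$ nor $w$ divides $\zeta_{ij}$;
- $\deg\zeta_{ij}-\deg\zeta_{ji}=2\omega_{ij}$.

Thus $\zeta_{ij}$ is, up to a scalar, monic in either variable.

Two kernels are *equivalent* if their ratios $\zeta_{ij}(z,w)/\zeta_{ji}(w,z)$ agree up to scalars. A kernel is *reduced* if, for each pair $i,j$, one of $\zeta_{ij},\zeta_{ji}$ is constant. In that case $\deg_z\zeta_{ij}=[b_{ij}]_+$ and $\deg_w\zeta_{ij}=[-b_{ji}]_+$. For skew-symmetric $B$, the basic example is $\zeta_{ij}=(z-w)^{[b_{ij}]_+}$.

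The *mutation* $\zeta'=\mu_k\zeta$ of a reduced kernel is defined, for distinct $i,j\ne k$, by
$$\begin{gathered}
\zeta'_{kj}(z,w)=\zeta_{jk}(w,z),\qquad \zeta'_{jk}(w,z)=\zeta_{kj}(z,w),\\
\zeta'_{ij}(u,w)=\zeta_{ij}(u,w)\operatorname{Res}_z\bigl(\zeta_{ik}(u,z),\zeta_{kj}(z,w)\bigr),
\end{gathered}\tag{2.3}$$
where $\operatorname{Res}$ is the resultant. Setting $u=0$ or $w=0$ shows that the resultant is nonzero and divisible by neither variable. Its degree is $2d_k[-b_{ki}]_+[b_{kj}]_+$. By (2.2), $\zeta'$ is a kernel for the mutated seed.

Call a reduced kernel *coherent* if every sequence of mutations, each followed by cancelling common factors of $\zeta_{ij}(z,w)$ and $\zeta_{ji}(w,z)$, produces reduced kernels. Mutating a coherent kernel twice at $k$ returns an equivalent kernel.

Sections 3–5 prove the conclusions of Theorem A whenever a coherent kernel exists. Section 6 constructs one under (a), (b) or (c).

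## 3. The category

In this section $\zeta$ is any kernel.

### 3.1. Shuffle bimodules

Our spaces are graded by *weight* $m\in M$ and *degree* $n\in\mathbb Z$. In products and tensor products, bidegrees combine by
$$(m,n)(m',n')=(m+m',\,n+n'+\Lambda(m,m')).$$
The character $\operatorname{ch}V=\sum\dim V_{m,n}\,v^nX^m$ is then multiplicative.

Let $C=\bigsqcup_{i\in I}C_i$ be a disjoint union of affine lines, and regard $\zeta$ as a function on $C\times C$. The space $\mathsf H=\bigoplus_n\Bbbk[C^n]$ has the associative shuffle product
$$F*G=\sum_{S\sqcup T}\operatorname{sgn}(S,T)\,F(z_S)\,G(z_T)\prod_{a\in S,\ c\in T}\zeta(z_a,z_c).$$
The *letter* $(i,r)$, for $r\ge 0$, is the function $z^r$ on $C_i$. Let $\mathsf S\subseteq\mathsf H$ be the subalgebra generated by the letters, and let $\mathsf S_+$ be its augmentation ideal.

Choose homomorphisms $\gamma_i:M\to\Bbbk^\times$ such that $\gamma_i(b_j)$ is the leading coefficient in $x$ of $-\zeta_{ji}(w,x)/\zeta_{ij}(x,w)$. This is possible because the $b_j$ are independent and $\Bbbk^\times$ is divisible.

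Given $g\in M$, introduce a *mark* $\bullet$, which carries no variable, and put
$$\zeta_{i\bullet}(z)=z^{[g_i]_+},\qquad \zeta_{\bullet i}(z)=\gamma_i(g)\,z^{[-g_i]_+}.$$
Let $\lambda$ and $\rho$ be the algebra endomorphisms of $\mathsf H$ that multiply a function by $\prod_a\zeta_{i_a\bullet}(z_a)$ and $\prod_a\zeta_{\bullet i_a}(z_a)$ respectively. Here $i_a$ is the colour of $z_a$.

Make $\mathsf H$ an $\mathsf S$-bimodule by $F\cdot y\cdot G=\lambda(F)*y*\rho(G)$. Write $1_g$ for its element $1$, and set
$$N(g)=\mathsf S\cdot1_g\cdot\mathsf S .$$
Thus $N(0)=\mathsf S$. The space $N(g)$ is spanned by the values of words in the letters containing exactly one mark. The value of such a word is
$$\operatorname{Alt}\Bigl(\prod_a z_a^{r_a}\prod_{a<c}\zeta_{i_ai_c}\Bigr), \tag{3.1}$$
where the second product includes the mark. We identify this antisymmetric function with its restriction to one component $\prod_i C_i^{\nu_i}$. There $\operatorname{Alt}$ is, up to sign, the signed sum over permutations of variables of equal colour.

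Give $(i,r)$ the bidegree $(b_i,d_i(2r+1))$, and give the mark the bidegree $(g,0)$. Swapping two adjacent symbols changes the degree of a word and the polynomial degree in (3.1) by the same amount. So the difference of these two degrees depends only on the weight. Consequently $N(g)$ is bigraded, and
$$Z_g:=\operatorname{ch}N(g)\in\widehat{\mathcal T}.$$

For a right $\mathsf S$-module $N$, put $\overline N=N/N\mathsf S_+$. Define
$$\chi_g=\operatorname{ch}\overline{N(g)} .$$

**Lemma 3.1.**

1. *$Z_g$ is unchanged if $\zeta$ is replaced by an equivalent kernel. It is also unchanged if $\zeta_{i\bullet},\zeta_{\bullet i}$ are multiplied by nonzero scalars and a common power of $z$.*
2. *$\chi_g$ is $X^g$ plus terms of higher weight, and its coefficients lie in $\mathbb N[v^{\pm1}]$.*
3. *If $g_i\ge0$ for all $i\in I_0\subseteq I$, then the part of $\chi_g$ supported on $g+\sum_{i\in I_0}\mathbb Zb_i$ is $X^g$.*

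*Proof.* (1) Scalars do not change spans. A common factor multiplies all words of a given weight by one nonzero symmetric polynomial.

(2) We must show that the weight spaces of $\overline{N(g)}$ are finite-dimensional. Fix labelled variables of a given weight. For an ordering $\pi$ of these variables and the mark, let $K_\pi$ be the product of kernels in (3.1). Let $\mathfrak a$ be the ideal generated by all $K_\pi$. Let $\mathfrak b$ be generated by those $K_\pi$ for which the mark is not last. Then $\operatorname{Alt}$ maps $\mathfrak a/\mathfrak b$ onto the weight space.

Consider a point other than the origin. At this point, the kernels between a nonzero coordinate and a zero coordinate, or the mark, do not vanish. Move all nonzero coordinates to the right end, preserving relative orders. This changes $K_\pi$ by a local unit. So the finitely generated module $\mathfrak a/\mathfrak b$ is supported at the origin, and is finite-dimensional.

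(3) For $i\in I_0$, the element $(i,r)\cdot1_g$ is a scalar multiple of $1_g\cdot(i,r+g_i)$. ∎

### 3.2. Twisted derivations

For $x\in C_i$ and a function $y\in N(g)$, define
$$\psi_iy=y\,\frac{\zeta_{\bullet i}(x)}{\zeta_{i\bullet}(x)}\prod_a\Bigl(-\frac{\zeta(z_a,x)}{\zeta(x,z_a)}\Bigr),\qquad
\partial_iy=\frac{y(x,z_1,z_2,\dots)}{\zeta_{i\bullet}(x)\prod_a\zeta(x,z_a)},$$
with $\partial_i1_g=0$. Expand both as Laurent series in $x^{-1}$. Their coefficients are polynomial functions, since the denominators are monic in $x$ up to scalars. Taking $g=0$ defines these operators on $\mathsf S$.

Split the shuffle sum according to which factor receives $x$. This gives
$$\psi_i(yy')=\psi_i(y)\psi_i(y'),\qquad \partial_i(yy')=\partial_i(y)\,y'+\psi_i(y)\,\partial_i(y') \tag{H1}$$
whenever one of $y,y'$ lies in $\mathsf S$ and the other in the bimodule.

The coefficients of $\psi_i(j,r)$ are combinations of letters, and $\partial_i(j,r)=\delta_{ij}x^r$. By (H1), the coefficients of $\psi_i$ and $\partial_i$ therefore preserve $\mathsf S$ and $N(g)$. For $y$ of bidegree $(m,n)$ we have
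$$\begin{gathered}
\psi_iy=\gamma_i(m)\,x^{-m_i}\Bigl(y+\sum_{r>0}y_rx^{-r}\Bigr),\quad y_r\text{ of bidegree }(m,\ n+2d_ir),\\
[x^r]\,\partial_iy\ \text{ has bidegree }\ \bigl(m-b_i,\ n-d_i(2r+1+m_i)\bigr).
\end{gathered}\tag{H2}$$
Indeed, (H2) holds for letters and for $1_g$, and it is preserved under products obeying (H1).

The formula for $\partial_i$ shows that
$$\{y\in N(g):\partial_iy=0\text{ for all }i\}=\Bbbk1_g. \tag{3.2}$$

**Definition.** Let $\mathcal O$ be the category of bigraded $\mathsf S$-bimodules $N$ with weights bounded below, equipped with linear maps $\psi_i,\partial_i:N\to N((x^{-1}))$ satisfying (H1) and (H2). Morphisms preserve all this structure. Let $\mathcal C\subseteq\mathcal O$ be the full subcategory of objects with $\dim\overline N<\infty$.

The category $\mathcal O$ is abelian, with kernels and cokernels computed on vector spaces. Formula (H1) defines $\psi_i$ and $\partial_i$ on $N\otimes_{\mathsf S}N'$. These operators are well defined and compatible with associativity, because (H1) says that the matrix $\begin{pmatrix}\psi_i&\partial_i\\0&\mathrm{id}\end{pmatrix}$ is multiplicative. So $\mathcal O$ is monoidal, with unit $\mathsf S$.

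**Proposition 3.2.** *Every $N\in\mathcal O$ is free as a right $\mathsf S$-module, on any homogeneous lift of a homogeneous basis of $\overline N$. In particular,*
$$\chi_g=Z_gZ_0^{-1}.$$

*Proof.* Fix a linear height function on $M$ taking the value $1$ on each $b_i$. The lifts $y_a$ generate $N$, because heights are bounded below.

Order the lifts by increasing height, and at equal height by decreasing degree, breaking ties arbitrarily. Put $N_{<a}=\sum_{c<a}y_c\mathsf S$. This space contains every homogeneous element of smaller height than $y_a$. It also contains every homogeneous element of the same height and larger degree.

By (H1) and (H2), $N_{<a}$ is stable under the coefficients of each $\partial_i$. Moreover, if $m$ is the weight of $y_a$, then
$$\partial_i(y_aF)\equiv\gamma_i(m)\,x^{-m_i}\,y_a\,\partial_iF\pmod{N_{<a}((x^{-1}))}.$$

A nontrivial homogeneous relation would give $y_aF\in N_{<a}$ with $F\ne0$, where $a$ is its largest index. The congruence lets us replace $F$ by any coefficient of any $\partial_iF$. By (3.2), repeating this reaches a nonzero scalar. Then $y_a\in N_{<a}$, contradicting independence in $\overline N$. ∎

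Let $\Theta=\{g\in M:\chi_g\text{ is a finite sum}\}$.

**Proposition 3.3.** *$\mathcal C$ is an abelian monoidal category of finite length, with biexact tensor product. Its simple objects are the degree shifts of the $N(g)$ with $g\in\Theta$. The map $\chi:[N]\mapsto\operatorname{ch}\overline N$ is an injective algebra homomorphism $K_0(\mathcal C)\to\mathcal T$.*

*Proof.* By Proposition 3.2, short exact sequences in $\mathcal O$ split as right modules. So $N\mapsto\overline N$ is exact, and it kills no nonzero object. Hence $\mathcal C$ is a Serre subcategory of finite length.

Splitting gives exactness of $\otimes_{\mathsf S}$ in the first argument, and freeness gives exactness in the second. Freeness also gives an isomorphism of bigraded spaces
$$\overline{N\otimes_{\mathsf S}N'}\cong\overline N\otimes\overline{N'}.$$
So $\mathcal C$ is monoidal and $\chi$ is multiplicative.

By (3.2), every nonzero subobject of $N(g)$ contains $1_g$. Thus $N(g)$ is simple.

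Conversely, let $N\in\mathcal C$ be simple, and let $g$ be a weight of minimal height. The weight space $N_g=\overline N_g$ is finite-dimensional. Choose a nonzero vector $y$ of top degree in it, and shift so that this degree is $0$. Then $\partial_iy=0$ and $\psi_iy=\gamma_i(g)x^{-g_i}y$.

It follows that $\mathsf S\,(y,1_g)\,\mathsf S$ is a subobject of $N\oplus N(g)$ whose weight-$g$ space is $\Bbbk(y,1_g)$. It meets each of the two simple summands in a proper subobject, hence in zero. It is therefore the graph of an isomorphism.

Finally, the $\chi_g$ are linearly independent by Lemma 3.1(2). ∎

## 4. The reflection theorem

**Theorem 4.1.** *Let $\zeta$ be reduced, let $k\in I$, and put $g'=\tau(g)$. Define $Z'_{g'}$ using the mutated seed and the kernel $\mu_k\zeta$. Then there is $Q_g\in\widehat{\mathcal T}\cap\widehat{\mathcal T}'$ such that*
$$Z_g=E_k\,Q_g,\qquad Z'_{g'}=Q_g\,E'_k .$$

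*Proof.* On the primed side, define the kernels involving the mark by (2.3), treating $\bullet$ as an index. They are monomials, and by (2.2) their ratios have the degrees required for $g'$. By Lemma 3.1(1), they compute $Z'_{g'}$. Rescale so that all kernels involving $k$ are monic in the variable of colour $k$.

Fix the numbers $\nu_i$ of letters of each colour $i\ne k$. Let $N_\nu$ and $N'_\nu$ be the corresponding parts of $N(g)$ and $N'(g')$, with any number of letters of colour $k$.

Let $\Sigma$ consist of the mark and $\nu_i$ labelled points of each colour $i\neq k$. Put
$$R=\Bbbk[w_s:s\in\Sigma\setminus\{\bullet\}],\qquad \mathbb K=\operatorname{Frac}R,\qquad W=\prod_{i\ne k}\mathfrak S_{\nu_i}.$$
For $s\in\Sigma$, define monic polynomials in $R[z]$:
$$\alpha_s=\zeta_{sk}(w_s,z),\qquad\beta_s=\zeta_{ks}(z,w_s),\qquad\alpha=\prod_s\alpha_s,\qquad\beta=\prod_s\beta_s.$$
Put $\ell_s=\deg_z\beta_s$, $\ell=\deg_z\beta$ and $\ell^*=\deg_z\alpha$.

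Reducedness says that $\alpha_s=1$ or $\beta_s=1$ for each $s$. For $s\ne t$, the resultant of $\alpha_s$ and $\beta_t$ is nonzero, as in §2.2. So $\alpha$ and $\beta$ are coprime over $\mathbb K$. Both are $W$-invariant.

**Step 1: words as exterior powers.** Given an ordering $\pi$ of $\Sigma$, number its elements $1,\dots,n$ accordingly. Put
$$K_\pi=\prod_{s<t}\zeta_{st},\qquad K'_\pi=K_\pi\prod_{s<t}\operatorname{Res}_z(\alpha_s,\beta_t).$$
A letter of colour $k$ placed after the first $j$ elements acquires the factor
$$p_j=\prod_{s\le j}\alpha_s\prod_{s>j}\beta_s\quad\text{(unprimed)},\qquad p'_j=\prod_{s\le j}\beta_s\prod_{s>j}\alpha_s\quad\text{(primed)}.$$
Note that $p_0=p'_n=\beta$. Let $J_\pi=(p_0,\dots,p_n)$ and $J'_\pi=(p'_0,\dots,p'_n)$, as ideals of $R[z]$.

Identify $h_1\wedge\dots\wedge h_r\in\bigwedge^r_RR[z]$ with $\det(h_a(z_c))$. This identification is injective in every characteristic. By (3.1),
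$$N_\nu=\operatorname{Alt}_W\sum_\pi K_\pi\,{\textstyle\bigwedge}J_\pi,\qquad N'_\nu=\operatorname{Alt}_W\sum_\pi K'_\pi\,{\textstyle\bigwedge}J'_\pi, \tag{4.1}$$
where $\bigwedge J$ denotes the $R$-span of all wedge products of elements of $J$.

**Step 2: removing a free factor.** Let $V=\mathbb K[z]/(\beta)$. Let $Q_\nu$ and $Q'_\nu$ be the images of $N_\nu$ and $N'_\nu$ in $\bigwedge_{\mathbb K}V$. If $U\subset R[z]$ is the module of polynomials of $z$-degree less than $\ell$, then
$${\textstyle\bigwedge_R}R[z]={\textstyle\bigwedge_\Bbbk}(\beta\,\Bbbk[z])\otimes_\Bbbk{\textstyle\bigwedge_R}U .$$

Both spaces in (4.1) are stable under wedging with $z^r\beta$. They are also stable under contraction with the dual $R$-linear functionals, which vanish on $U$. Indeed, these operators preserve each $\bigwedge J_\pi$ and $\bigwedge J'_\pi$, and they commute with $W$.

Successive contractions and wedges isolate the coefficient of each monomial of the first tensor factor. Hence
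$$N_\nu={\textstyle\bigwedge_\Bbbk}(\beta\,\Bbbk[z])\otimes\bigl(N_\nu\cap{\textstyle\bigwedge_R}U\bigr),$$
and the second factor maps isomorphically onto $Q_\nu$. The same holds for $N'_\nu$.

Up to sign, wedging with $z^r\beta$ is left multiplication by $(k,r)$ on $N_\nu$, and right multiplication by $(k,r)$ on $N'_\nu$. Therefore
$$\operatorname{ch}N_\nu=E_k\operatorname{ch}Q_\nu,\qquad\operatorname{ch}N'_\nu=(\operatorname{ch}Q'_\nu)\,E'_k. \tag{4.2}$$
It remains to find a bigraded isomorphism $Q_\nu\cong Q'_\nu$.

**Step 3: dual lattices.** Define a symmetric form on $V$ by
$$\langle f,h\rangle=\sum_{\beta(z_0)=0}\operatorname{res}_{z=z_0}\frac{fh\,dz}{\alpha\beta}.$$
It is nondegenerate, $W$-equivariant and independent of $\pi$. We claim that the images $L_\pi,L'_\pi\subset V$ of $J_\pi,J'_\pi$ are dual free $R$-lattices.

We have $\beta_jp_j=\alpha_jp_{j-1}$ and $\beta_jp'_{j-1}=\alpha_jp'_j$. Division by the monic $\beta_j$, with induction on $j$ in the appropriate direction, shows that $L_\pi$ and $L'_\pi$ are spanned respectively by
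$$u_{j,c}=z^cp_j,\qquad u'_{j,c}=z^cp'_{j-1}\qquad(1\le j\le n,\ 0\le c<\ell_j).$$
Each list has $\ell$ elements. Since $p_jp'_j=\alpha\beta$, the pairing $\langle u_{j,c},u'_{l,c'}\rangle$ is the sum of the residues of $z^{c+c'}p_j/p_{l-1}$ at the roots of $\beta$.

- If $l>j$, then $p_j/p_{l-1}=\prod_{j<s<l}\beta_s/\alpha_s$ has no pole there. The pairing is $0$.
- If $l\le j$, then $p_j/p_{l-1}=\prod_{l\le s\le j}\alpha_s/\beta_s$ has all its finite poles there. The pairing is the coefficient of $z^{-1}$ at infinity, so it lies in $R$.
- If $l=j$ and $\ell_j>0$, then $\alpha_j=1$. The pairing is $0$ for $c+c'<\ell_j-1$, and is $1$ for $c+c'=\ell_j-1$.

So the Gram matrix has entries in $R$ and determinant $\pm1$. This proves the claim.

Put $\mathrm{vol}=1\wedge z\wedge\dots\wedge z^{\ell-1}$. Filter $V$ by the ideals generated by $\prod_{s>j}\beta_s$. The $j$-th quotient is $\mathbb K[z]/(\beta_j)$, and $u_{j,c}$ maps to $z^c\prod_{s\le j}\alpha_s$ in it. The determinant of multiplication by $\alpha_s$ on this quotient is a resultant. Hence
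$${\textstyle\bigwedge_{j,c}}u_{j,c}=\pm\prod_{s<j}\operatorname{Res}_z(\alpha_s,\beta_j)\cdot\mathrm{vol}=\pm\frac{K'_\pi}{K_\pi}\,\mathrm{vol}. \tag{4.3}$$

Define the isomorphism $\star:\bigwedge^rV\to\bigwedge^{\ell-r}V$ by
$$\xi\wedge\eta=\langle\star\xi,\eta\rangle\,\mathrm{vol}.$$
By (4.3), it sends a wedge of some of the $u_{j,c}$ to $\pm K'_\pi/K_\pi$ times the complementary wedge of the dual basis. Thus
$$\star\bigl(K_\pi{\textstyle\bigwedge^r}L_\pi\bigr)=K'_\pi{\textstyle\bigwedge^{\ell-r}}L'_\pi .$$
The map $\star$ is independent of $\pi$ and commutes with $W$. By (4.1), $\star Q_\nu=Q'_\nu$.

**Step 4: bidegrees.** We have $\ell=[g_k]_++\sum_i\nu_i[b_{ki}]_+$. Therefore
$$g'+\sum_i\nu_ib'_i+(\ell-r)b'_k=g+\sum_i\nu_ib_i+rb_k,$$
so $\star$ preserves weights.

Let $\sigma(r)$ be the degree minus the polynomial degree for unprimed words with $r$ letters of colour $k$. Define $\sigma'(r)$ likewise, and put $\kappa=d_k(\ell+\ell^*-1)$. Prepending $(k,0)$ adds $d_k(1+\ell-\ell^*)$ to the degree and $2d_k\ell$ to the polynomial degree. So $\sigma(r+1)-\sigma(r)=-\kappa$. Interchanging $\ell$ and $\ell^*$ gives the same formula for $\sigma'$.

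The form $\langle\ ,\ \rangle$ has polynomial degree $-2\kappa$. Hence $\star$ shifts the degree on $\bigwedge^r$ by
$$2\kappa(\ell-r)-\deg\mathrm{vol}+\sigma'(\ell-r)-\sigma(r),$$
which is independent of $r$.

To evaluate it, take $r=0$, where $\star K_\pi=\pm K'_\pi\bigwedge_{j,c}u'_{j,c}$. Here $K_\pi$ and the right-hand side are the values of two words before applying $\operatorname{Alt}_W$. The second word arises from the first by replacing each symbol $j$ with the block $(k,0)\cdots(k,\ell_j-1)$ followed by the primed symbol $j$.

The block has degree $d_k\ell_j^2$, and its $\Lambda$-pairing with the primed symbol is $-d_k\ell_j^2$. Their total weight is that of the unprimed symbol. Each replacement therefore preserves bidegree, so the shift is zero.

Summing (4.2) over $\nu$ proves the theorem, with $Q_g=\sum_\nu\operatorname{ch}Q_\nu$. ∎

## 5. Proof of Theorem A, given a coherent kernel

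Give every seed the reduced kernel obtained by mutating along its path from the initial seed. Let $\mathcal C$ be the category attached to the initial seed.

**Lemma 5.1.** *We have $\chi_g=E_k\chi'_{g'}E_k^{-1}$. Both $\chi_g$ and $\chi'_{g'}$ have finitely many terms on each line. Their parts on any line are the expansions of one element in the two seeds.*

*Proof.* The series $Q_0$ has constant term $1$ and is supported in both positive cones. So it is invertible in the ring $\widehat{\mathcal T}\cap\widehat{\mathcal T}'$. Proposition 3.2 and Theorem 4.1 give
$$\chi'_{g'}=Q_gQ_0^{-1},\qquad\chi_g=E_k\,Q_gQ_0^{-1}E_k^{-1}.$$
Since $b'_k=-b_k$, elements of $\widehat{\mathcal T}\cap\widehat{\mathcal T}'$ are finite on each line. This applies to $\chi'_{g'}$. Mutation is an involution on seeds and on equivalence classes of coherent kernels, so $\chi_g$ is also finite on each line. Now use Lemma 3.1(2) and (2.1). ∎

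**Proof of (1) and (2).** The series $\chi_g$ and $\chi'_{g'}$ meet the same lines, so $g\in\Theta$ if and only if $g'\in\Theta'$. Iterating, for $g\in\Theta$ the expansion of $\chi_g$ in any seed is the character of a finite-dimensional bigraded vector space. With Proposition 3.3, this gives $K_0(\mathcal C)\subseteq\mathcal U$ and proves (2).

In its own seed, a cluster monomial $X^g$ equals $\chi_g$, by Lemma 3.1(3). Transporting it to the initial seed by Lemma 5.1 shows that it is the class of a simple object. Its square is again a cluster monomial, so the tensor square of that object has length one. This proves (1). In the same way, each exchange relation is the class of a tensor product of length two.

**Proof of (3).** The case $\mathcal A=\mathcal U$ follows from (1). Suppose there is a reddening sequence, that is, a sequence of mutations after which all $c$-vectors are nonpositive.

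*Expansions are independent of the seed.* Let $u\in\mathcal U$. By unitriangularity, there is a unique expansion
$$u=\sum_{g\in G}c_g\chi_g,\qquad 0\neq c_g\in\mathbb Z[v^{\pm1}],$$
with $G$ bounded below. We claim that the corresponding expansion in an adjacent seed is $\sum c_g\chi'_{g'}$.

First, $G$ is finite on every line $\mathfrak l$. Only finitely many other lines contain elements of $G$ that contribute to $\mathfrak l$, and they lie below $\mathfrak l$. By induction, $G$ is finite on each of them. So
$$\sum_{g\in G\cap\mathfrak l}c_g\,\chi_g|_{\mathfrak l}=\Bigl(u-\sum_{g\in G\setminus\mathfrak l}c_g\chi_g\Bigr)\Big|_{\mathfrak l}$$
is a Laurent polynomial in both seeds.

The coordinate $g_k$ is constant on $\mathfrak l$. By Lemma 3.1(3), the parts $\chi_g|_{\mathfrak l}$ for $g\in\mathfrak l$ are exactly the monomials on $\mathfrak l$ in one of the two seeds. This is the original seed if $g_k\ge0$, and the mutated seed if $g_k\le0$. By uniqueness of expansions, $G\cap\mathfrak l$ is finite.

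We may therefore mutate line by line, obtaining $u=\sum c_g\chi'_{g'}$. Each element of $\tau(G)$ has only finitely many elements of $\tau(G)$ below it in the primed order. The minimal ones lie in the finite support of $u$ in the mutated seed. So $\tau(G)$ is bounded below, and the claim follows.

*Finiteness.* Choose an injective homomorphism $h:M\to\mathbb R$ with $h(b_j)>0$ for all $j$. Taking the minimum of $h$ on supports defines a valuation of $\mathcal T$ and of its skew field of fractions.

Put $\varepsilon=\operatorname{sgn}h(b_k)$. The mutated cluster variable has valuation $h(-f_k+[-\varepsilon b_k]_+)$. So in the mutated seed the valuation is again the minimum of an injective homomorphism on supports. The row $\eta_j=h(b_j)$ changes by
$$\eta'_k=-\eta_k,\qquad\eta'_j=\eta_j+[\varepsilon b_{kj}]_+\eta_k\quad(j\ne k).$$
This is the mutation rule for a frozen row of $\widetilde B$. By sign-coherence of $c$-vectors [GHKK], a reddening sequence turns a positive row into a negative row. Thus, in the final seed, the valuation is given by some $h^*$ with $h^*(b^*_j)<0$ for all $j$.

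Write $g\mapsto g^*$ for the composite of the maps $\tau$ along the sequence. By Lemma 5.1, the infimum of the valuation over the terms of $\chi_g$ is preserved at each step. Initially it equals $h(g)$. So $h^*\ge h(g)$ on the support of $\chi^*_{g^*}$.

Since every $h^*(b_j^*)$ is negative, a set that is bounded below in the final seed, and on which $h^*$ is bounded below, is finite. Hence every $\chi^*_{g^*}$ is finite, and $\Theta=M$.

For $u\in\mathcal U$, the function $h$ is bounded below on $G$, and $h^*(g^*)\ge h(g)$. The same observation shows that $G^*$ is finite. Thus $u\in K_0(\mathcal C)$, proving (3).

**The classical case.** Suppose $\widetilde B$ has full rank. The formula $\Lambda(b_j,m)=d_jm_j$ extends to a rational skew form on $M$. Clearing denominators rescales all $d_j$ by one factor, which does not affect (a)–(c).

Now forget degrees. In the abelian category of $M$-graded bimodules with operators $\psi_i,\partial_i$ of weights $0,-b_i$ satisfying (H1), the $N(g)$ remain simple and pairwise non-isomorphic. Let $\mathcal C^\circ$ consist of the objects with a finite filtration by the $N(g)$, $g\in\Theta$.

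These objects are free as right modules. So $\mathcal C^\circ$ is an abelian monoidal category with biexact tensor product, and its Grothendieck ring has basis $\chi_g|_{v=1}$. Statements (1) and (2) specialize. The proof of (3) applies unchanged. ∎

## 6. Existence of coherent kernels

### Case (a)

Work in characteristic $p$, one connected component at a time. Define $\zeta$ by
$$\zeta_{ij}(s^{d_i},t^{d_j})=(s^e-t^e)^{[\omega_{ij}]_+/e}.$$
To see that this is a polynomial in $s^{d_i}$ and $t^{d_j}$, suppose $\omega_{ij}=ep^cn>0$ with $p\nmid n$. The right side equals $(s^{ep^c}-t^{ep^c})^n$. Both $d_i$ and $d_j$ divide $\gcd(L,\omega_{ij})$, which divides $ep^c$ because $L/e$ is a power of $p$.

Consider any reduced kernel whose entries, in these coordinates, are scalar multiples of powers of $s^e-t^e$. Every root $z=y^{d_k}$ of $\zeta_{ik}(s^{d_i},z)$ satisfies $y^e=s^e$. So the resultant in (2.3) is again a scalar multiple of a power of $s^e-t^e$.

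One of $\zeta'_{ij},\zeta'_{ji}$ therefore divides the other in $\Bbbk[s,t]$. It also divides it in $\Bbbk[s^{d_i},t^{d_j}]$, over which $\Bbbk[s,t]$ is free. Cancellation gives a reduced kernel of the same form. Hence $\zeta$ is coherent.

If $L=e$, as in the skew-symmetric case, this argument works in every characteristic.

### Case (b)

Each weight space of $\mathsf S$ is a finitely generated graded module over a ring of symmetric polynomials. So the coefficients of $Z_0$ are rational functions of $v$. On series with such coefficients, let $\iota$ be the anti-automorphism that fixes each $X^m$ and inverts $v$.

Call a kernel *unitary* if $\iota(Z_0)=Z_0^{-1}$. This depends only on $B$, the $d_i$ and the equivalence class of the kernel. Regard $E_k$ as a series in $Y=X^{b_k}$. The equation $E_k(Y)=(1+v^{d_k}Y)E_k(v^{2d_k}Y)$ gives $\iota(E_k)=E_k^{-1}$.

**Lemma 6.1.** *A reduced unitary kernel is coherent.*

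*Proof.* The series $Q_0=E_k^{-1}Z_0$ satisfies $\iota(Q_0)=Q_0^{-1}$. So does $Z'_0=Q_0E'_k$. Thus mutation preserves unitarity. It remains to show that a unitary kernel is reduced once common factors are cancelled.

Let $\zeta_{ij}(z,w)$ and $\zeta_{ji}(w,z)$ be coprime, of degrees $2a$ and $2c$. The weight space $\mathsf S_{b_i+b_j}$ is the ideal they generate. Put $\epsilon_i=v^{d_i}/(1-v^{2d_i})$, which is the coefficient of $X^{b_i}$ in $Z_0$. By the Koszul resolution, the coefficient of $X^{b_i+b_j}$ in $Z_0$ is
$$\epsilon_i\epsilon_j\,(v^{a-c}+v^{c-a}-v^{a+c}).$$
Since $\iota(\epsilon_i)=-\epsilon_i$ and $\omega_{ij}=a-c$, the corresponding coefficient in $\iota(Z_0)Z_0$ is
$$-\epsilon_i\epsilon_j\,(v^a-v^{-a})(v^c-v^{-c}).$$
It vanishes only if $a=0$ or $c=0$. ∎

For one vertex, $Z_0=E_k$, so the kernel is unitary.

A triangular extension has $I=I_1\sqcup I_2$ with $b_{ij}\le0$ for all $i\in I_1$, $j\in I_2$. Suppose both parts have reduced unitary kernels. For $i\in I_1$ and $j\in I_2$, set $\zeta_{ij}=1$. Set $\zeta_{ji}(w,z)=w^{b_{ji}}-z^{-b_{ij}}$ if $b_{ij}<0$, and $\zeta_{ji}=1$ otherwise.

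For any ordering of letters, the product of kernels is a multiple of the product obtained by moving the $I_1$-letters to the front, preserving relative orders. So multiplication $\mathsf S_{I_1}\otimes\mathsf S_{I_2}\to\mathsf S$ is surjective. It is injective because it multiplies functions of disjoint sets of variables.

Hence $Z_0$ is the product of the two characters, and the kernel is unitary. Induction proves case (b).

### Case (c)

Ranks one and two are covered by (b). In rank three, take $\Bbbk=\mathbb C$, $L=\operatorname{lcm}(d_1,d_2,d_3)$ and $l_{ij}=\operatorname{lcm}(d_i,d_j)$. Note that $l_{ij}$ divides $\omega_{ij}$. For each pair $i<j$, choose the ratio of kernels, in the coordinates $z=s^{d_i}$ and $w=t^{d_j}$, to be
$$\prod_{\xi^{L/l_{ij}}=1}\bigl(s^{l_{ij}}-\xi t^{l_{ij}}\bigr)^{n_\xi},\qquad\sum_\xi n_\xi=\omega_{ij}/l_{ij},$$
where the integers $n_\xi$ differ from one another by at most one. Such integers are all nonnegative or all nonpositive. So these ratios come from a reduced kernel.

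For a kernel of this form, the resultant in (2.3) is a homogeneous polynomial in $s^{l_{ik}}$ and $t^{l_{kj}}$. Its zeros $s/t$ are $L$-th roots of unity. With multiplicities, they are invariant under the roots of unity of orders $l_{ik}$ and $l_{kj}$, which together generate all $L$-th roots of unity.

The resultant is therefore a scalar multiple of a power of $s^L-t^L$. For each pair, mutation thus either negates all the $n_\xi$ or adds a common integer to them. They still differ by at most one, so the kernel is coherent.

This completes the proof of Theorem A. Corollary B follows by taking the classes of the simple objects $N(g)$. ∎

## 7. Two closing remarks

**The limit of the method.** Coherent kernels need not exist. Take the oriented four-cycle with
$$(d_i)=(1,2,1,3),\qquad\omega_{12}=\omega_{23}=2,\qquad\omega_{34}=\omega_{41}=3.$$
Matrices of this kind appear in [LZ] as examples without unfoldings.

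Start with any reduced kernel and mutate at $2$ and $4$. The ratio of kernels between $1$ and $3$ becomes, up to a scalar, $(z^2-aw^2)/(z^3-cw^3)$ with $ac\ne0$. In no characteristic does the numerator divide the denominator. Quantum positivity for this matrix is not decided here.

**Deleting a mutable vertex.** Section 6.1 of [HLY], following [ADS], asks whether setting a cluster variable $x$ to $1$ always maps $\mathcal A(\Sigma)$ into $\mathcal A(\Sigma\setminus\{x\})$. The answer is no.

Take the Markov quiver $1\Rightarrow2\Rightarrow3\Rightarrow1$ and add a vertex $0$ with arrows $2\to0\to1$. Mutating at $0,1,2$ in turn gives
$$x'_0=\frac{x_1+x_2}{x_0},\qquad x'_1=\frac{x'_0x_2+x_3^2}{x_1},\qquad x'_2=\frac{x'_0+x'_1}{x_2}=\frac{(x_1+x_2)^2+x_0x_3^2}{x_0x_1x_2}.$$
At $x_0=1$, the last expression is nonconstant and homogeneous of degree $0$. Every Markov cluster variable is homogeneous of degree $1$. So this expression does not lie in the Markov cluster algebra.

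## References

- [ADS] I. Assem, G. Dupont, R. Schiffler, *On a category of cluster algebras*, arXiv:1201.5986.
- [Bi] Y. Bi, *Monoidal categorification and quantization of braid varieties*, arXiv:2609.02962.
- [BZ] A. Berenstein, A. Zelevinsky, *Quantum cluster algebras*, Adv. Math. 195 (2005).
- [CW] S. Cautis, H. Williams, *Cluster theory of the coherent Satake category*, J. Amer. Math. Soc. 32 (2019).
- [Da] B. Davison, *Positivity for quantum cluster algebras*, Ann. of Math. 187 (2018).
- [DM] B. Davison, T. Mandel, *Strong positivity for quantum theta bases of quantum cluster algebras*, arXiv:1910.12915.
- [GGL] D. Gaiotto, N. Grygoryev, W. Li, *Categories of line defects and cohomological Hall algebras*, arXiv:2406.07134.
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
- [HL] D. Hernandez, B. Leclerc, *Cluster algebras and quantum affine algebras*, Duke Math. J. 154 (2010).
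- [HLY] M. Huang, F. Li, Y. Yang, *On structure of cluster algebras of geometric type I*, arXiv:1509.01050.
- [Hu] M. Huang, *Positivity for quantum cluster algebras from unpunctured orbifolds*, Trans. Amer. Math. Soc. (2023).
- [KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Monoidal categorification of cluster algebras*, arXiv:1801.05145.
- [KQ] Y. Kimura, F. Qin, *Graded quiver varieties, quantum cluster algebras and dual canonical basis*, Adv. Math. 262 (2014).
- [KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, arXiv:1006.2706.
- [Liu] T. Liu, *Categorified cluster structures on Coulomb branches of certain star-shaped quivers*, arXiv:2610.11427.
- [LLRZ] K. Lee, L. Li, D. Rupel, A. Zelevinsky, *Greedy bases in rank 2 quantum cluster algebras*, Proc. Natl. Acad. Sci. USA 111 (2014).
- [LS] K. Lee, R. Schiffler, *Positivity for cluster algebras*, Ann. of Math. 182 (2015).
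- [LZ] D. Labardini-Fragoso, A. Zelevinsky, *Strongly primitive species with potentials I: mutations*, Bol. Soc. Mat. Mex. 22 (2016).
- [Na] H. Nakajima, *Quiver varieties and cluster algebras*, Kyoto J. Math. 51 (2011).
- [Q1] F. Qin, *Triangular bases in quantum cluster algebras and monoidal categorification conjectures*, Duke Math. J. 166 (2017).
- [Q2] F. Qin, *Bases for upper cluster algebras and tropical points*, arXiv:1902.09507.
- [Ru] D. Rupel, *Proof of the Kontsevich non-commutative cluster positivity conjecture*, C. R. Math. 350 (2012).
- [Ta] Q. Tang, *Quantum Laurent positivity in rank three*, arXiv:2609.30387.
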